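\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Lie}{\mathsf L}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Lagrangian controllability by tangential control]{Lagrangian controllability of the Navier--Stokes system by tangential control on an arbitrarily small part of the wall}
\author{Claude}
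\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier--Stokes equations in a smooth bounded domain in two or three dimensions. The wall is impermeable. The only control is its tangential velocity on an arbitrarily small open patch, and the no-slip condition holds elsewhere. We prove that, on any time interval, the fluid particles can be made to follow any prescribed smooth incompressible motion, with arbitrary accuracy in $C^m$ on compact subsets of the domain. The controlled solution is smooth. This answers the question of Glass and Horsin on the approximate Lagrangian controllability of the Navier--Stokes equations in the case of no-slip walls, and it does so without inflow or outflow. As applications, we identify the closure of the reachable set of a transported scalar, and we show that sliding the patch gives arbitrarily good mixing and heat transfer in arbitrarily short time.
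\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded connected open set with $C^\infty$ boundary $\Gamma$ and outward unit normal $\bm n$. Given $T>0$ and a nonempty open set $\Gamma_0\subset\Gamma$, we study the system
\begin{equation}\label{NS}
\begin{aligned}
\partial_t\bm y+(\bm y\cdot\nabla)\bm y-\Delta\bm y+\nabla p&=0&&\text{in }Q=(0,T)\times\Omega,\\
\dv\bm y&=0&&\text{in }Q,\\
\bm y&=\bm u&&\text{on }(0,T)\times\Gamma,\\
\bm y(0)&=\bm y_0&&\text{in }\Omega,
\end{aligned}
\end{equation}
with controls subject to
\begin{equation}\label{tang}
\bm u\cdot\bm n=0\ \text{ on }\Gamma,\qquad \bm u=0\ \text{ on }\Gamma\setminus\Gamma_0.
\end{equation}
Any positive viscosity can be reduced to one by rescaling time and velocity. The particle starting at $x$ has position $X_t(x)$, where
\begin{equation}\label{particles}
\partial_tX_t(x)=\bm y(t,X_t(x)),\qquad X_0(x)=x.
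\end{equation}
An \emph{incompressible motion} is a smooth family $(\Phi_t)_{0\le t\le T}$ of volume preserving diffeomorphisms of $\overline\Omega$ with $\Phi_0=\mathrm{id}$. We ask which of these motions the controls \eqref{tang} can approximate.

This question underlies the optimal control of mixing by moving walls. Gong, Hu, Mateos, Singler and Zhang \cite{GHMSZ} analyzed and discretized a tangential Dirichlet control problem for the stationary Stokes equations with an $L^2$ penalty. They were motivated by the effect of wall motion on mixing and heat transfer (see, e.g., \cite{GTD}), and they named the Navier--Stokes equations as a goal. For tangential forcing through Navier slip conditions, optimal mixing controls are characterized and computed in \cite{Hu,HuWu,ZHW}. Tangential feedback stabilization is studied in \cite{BLT}. These works do not determine which arrangements of the fluid are within reach of the control.

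The control of particle positions is known as Lagrangian controllability. Glass and Horsin showed that a curve or surface made of fluid particles can be moved close to a prescribed one, first for the Euler equations \cite{GH10,GH12} and then for quasi-static Stokes flow \cite{GH16}. In \cite{GH16} they left the Navier--Stokes equations as an open problem. The closest result that we know is due to Liao, Sueur and Zhang \cite{LSZ}, who built on \cite{CMS} to treat Navier slip conditions on the uncontrolled wall. In all of these results the fluid may cross the controlled part of the boundary. Nersesyan \cite{Ner} approximately controlled the flow map on the three-dimensional torus by a finite-dimensional body force. We are not aware of a corresponding result for Navier--Stokes flow with no-slip walls or in a closed container.

Our main result, Theorem \ref{main}, states that \emph{every} incompressible motion can be approximated. Given $\Phi$, a compact set $K\subset\Omega$, an integer $m$ and $\eta>0$, there is a smooth control satisfying \eqref{tang} for which \eqref{NS} has a smooth solution with
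\[
\max_{0\le t\le T}\|X_t-\Phi_t\|_{C^m(K)}<\eta .
\]
There is no restriction on $T$, on the size of $\bm y_0$, on the topology of $\Omega$, or on the size and position of $\Gamma_0$. The whole flow map is prescribed, and it is prescribed at all times. For example, an inkblot in a closed vessel can be led through any volume preserving sequence of shapes by sliding one small piece of the wall.

The proof combines three mean effects of fast oscillations.
\begin{enumerate}
\item A short tangential wave on the wall drives a current inside a thin layer. A variable current takes in and releases fluid, so the interior flow sees a permeable wall.
\item An oscillating potential flow creates a steady slip along a wall at rest. Such a flow can be generated from $\Gamma_0$, so the interior flow sees a tangential control on all of $\Gamma$.
\item Oscillating potential flows transport particles and vorticity by their Stokes drift. With the whole boundary available, these drifts approximate every divergence free field tangent to $\Gamma$.
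\end{enumerate}
The effects themselves are classical. The first is related to the waving sheets of Taylor and Blake \cite{Tay,Bla}. The second is Rayleigh streaming \cite{Ray,Nyb,VB}. The third leads to the Craik--Leibovich equation \cite{CL}, whose derivation by two time scales and commutators appears in \cite{VPH}. Fast oscillating controls are also a standard way to produce brackets and quadratic terms \cite{SL,AS}.

The main difficulty is that we need large mean effects, while strong boundary layers may be unstable. We therefore add many weak layers, one at a time, each much thinner than the previous ones, in the manner of Nash \cite{Nash}. Each layer is stable by Hardy's inequality, as in Hopf's estimate \cite{Hopf}. The permitted strength of a layer depends only on $\Omega$, and not on the flow to which it is added. Hence finitely many steps suffice.

Section \ref{sec:analysis} proves the stability estimate, and Section \ref{sec:layers} constructs the oscillating solutions. The main result is stated and proved in Section \ref{sec:control}. Section \ref{sec:appl} contains the applications.

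\section{Analysis of the Dirichlet Problem with Oscillating Data}\label{sec:analysis}

We first fix notation. \emph{Smooth} means $C^\infty$ up to the boundary, including $t=0$ and $t=T$. The norm and inner product of $L^2(\Omega)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. We set $\delta(x)=\operatorname{dist}(x,\Gamma)$. In a fixed collar of $\Gamma$, the field $\bm N=\nabla\delta$ is smooth and constant along normals, and $\bm N=-\bm n$ on $\Gamma$. Hardy's inequality reads
\[
\|\bm v/\delta\|\le C_H\|\nabla\bm v\|\qquad\text{for }\bm v\in\bm H^1_0(\Omega),
\]
and we fix $\kappa=1/(4C_H)$. A function is \emph{delayed} if it vanishes for $t$ near $0$. For a family of functions, we require the same neighborhood of $0$ for all members.

We write $[\bm a,\bm b]=(\bm a\cdot\nabla)\bm b-(\bm b\cdot\nabla)\bm a$ and
\[
\Lie_{\bm a}\bm v=(\bm a\cdot\nabla)\bm v+\sum_iv_i\nabla a_i .
\]
This is the Lie derivative of $\bm v$, regarded as a one-form. Thus
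\begin{equation}\label{Lie}
\Lie_{\bm a}\nabla f=\nabla(\bm a\cdot\nabla f),\qquad
\Lie_{\bm a}\Lie_{\bm b}-\Lie_{\bm b}\Lie_{\bm a}=\Lie_{[\bm a,\bm b]},\qquad
\Lie_{\bm v}\bm v=(\bm v\cdot\nabla)\bm v+\tfrac12\nabla|\bm v|^2 .
\end{equation}

We call $\bm y_0$ \emph{admissible} if \eqref{NS} with $\bm u=0$ has a smooth solution $\bm y^*$ on some interval $[0,t_0]$, $t_0>0$. The state of rest is admissible, and every divergence free field in $\bm H^1_0(\Omega)$ becomes admissible after an arbitrarily short uncontrolled evolution. An admissible $\bm y_0$ is fixed from now on.

\begin{definition}
Let $\bm S$ be a smooth delayed vector field. An \emph{$\bm S$-flow} is a smooth field $\bm y$ on $\overline Q$ that equals $\bm y^*$ for small $t$ and satisfies, for some smooth $p$,
\begin{equation}\label{CL}
\partial_t\bm y-\Delta\bm y+\Lie_{\bm y+\bm S}\,\bm y+\nabla p=0,\qquad\dv\bm y=0 .
\end{equation}
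No boundary condition is imposed. When $\bm S=0$ we call $\bm y$ a \emph{flow}.
\end{definition}

By \eqref{Lie}, a flow is the unique smooth solution of \eqref{NS} with its own trace as boundary datum. This trace is delayed.

\subsection{Regularity results}

Let $\mathcal B$ be a linear differential operator of order at most one in $x$, with smooth coefficients on $\overline Q$. Consider
\begin{equation}\label{lin}
\partial_t\bm v-\Delta\bm v+\mathcal B\bm v+\nabla p=\bm f,\qquad\dv\bm v=0,\qquad\bm v|_\Gamma=\bm g,\qquad\bm v(0)=0 .
\end{equation}
Let $\bm W$ be the space of divergence free fields in $H^1(0,T;\bm L^2)\cap L^2(0,T;\bm H^2\cap\bm H_0^1)$ that vanish at $t=0$. We use the following classical facts; see \cite{Gal,Tem,Tem82}.
\begin{itemize}
\item If $\bm g=0$ and $\bm f\in\bm L^2(Q)$, then \eqref{lin} has a unique solution in $\bm W$, and
\begin{equation}\label{Lambda}
\|\bm v\|_{\bm W}\le\Lambda\|\bm f\|_{L^2(Q)} .
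\end{equation}
The constant $\Lambda\ge1$ stays bounded when the coefficients of $\mathcal B$ stay bounded.
\item If $\bm f$ and $\bm g$ are smooth and delayed and $\int_\Gamma\bm g\cdot\bm n=0$, then \eqref{lin} has a smooth solution, which vanishes for as long as the data do. Solutions in $\bm W$ with smooth delayed $\bm f$ are also smooth when $(\bm v\cdot\nabla)\bm v$ is added to the equation.
\item The stationary Stokes problem with force in $H^{m}$, divergence in $H^{m+1}$ and compatible trace in $H^{m+3/2}$ has a unique velocity in $H^{m+2}$, depending continuously on the data, for every $m\ge0$.
\end{itemize}

\begin{lemma}\label{newton}
There is $c=c(\Omega,T)>0$ with the following property. Suppose that \eqref{Lambda} holds, that $\bm f$ is smooth and delayed, and that $\Lambda^2\|\bm f\|_{L^2(Q)}\le c$. Then \eqref{lin}, with $\bm g=0$ and with $(\bm v\cdot\nabla)\bm v$ added on the left, has a smooth delayed solution. For every $m$ there are $m'$ and $C$, depending only on $m,\Omega,T$, such that
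\begin{equation}\label{poly}
\|\bm v\|_{C^m(\overline Q)}\le C\big(\Lambda+\|\mathcal B\|_{C^{m'}}+\|\bm f\|_{C^{m'}}\big)^{m'}\|\bm f\|_{C^{m'}} .
\end{equation}
Here $\|\mathcal B\|_{C^{m'}}$ is the norm of the coefficients.
\end{lemma}

\begin{proof}
Since $d\le3$,
\[
\|(\bm v\cdot\nabla)\bm v'\|_{L^2(Q)}\le\|\bm v\|_{L^\infty(L^6)}\|\nabla\bm v'\|_{L^2(L^3)}\le C\|\bm v\|_{\bm W}\|\bm v'\|_{\bm W}.
\]
The contraction principle gives a solution with $\|\bm v\|_{\bm W}\le2\Lambda\|\bm f\|_{L^2(Q)}$. It is smooth and delayed. For small $c$, the equation linearized at $\bm v$ satisfies \eqref{Lambda} with constant $2\Lambda$.

For $j\ge1$, the field $\partial_t^j\bm v$ solves this linearized equation. Its right side consists of $\partial_t^j\bm f$ and of terms that are linear or quadratic in $\partial_t^i\bm v$, $i<j$. By induction, every $\|\partial_t^j\bm v\|_{\bm W}$ has a bound of the form \eqref{poly}, and hence so does every $\max_t\|\partial_t^j\bm v\|_{H^2}$. For $l\ge2$, multiplication maps $H^l\times H^{l-1}$ into $H^{l-1}$. The stationary Stokes estimate therefore turns such bounds for all time derivatives in $H^l$ into such bounds in $H^{l+1}$. Induction on $l$ proves \eqref{poly}.
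\end{proof}

\begin{corollary}\label{stable}
Let $\bm y$ be an $\bm S$-flow. Let $\bm S_j\to\bm S$ and $\bm g_j\to\bm y|_\Gamma$ be delayed sequences converging in $C^\infty$, with $\int_\Gamma\bm g_j\cdot\bm n=0$. For large $j$ there are $\bm S_j$-flows $\bm y_j$ with trace $\bm g_j$, and $\bm y_j\to\bm y$ in $C^\infty(\overline Q)$.
\end{corollary}

\begin{proof}
Add to $\bm y$ the stationary Stokes extension of $\bm g_j-\bm y|_\Gamma$. The sum solves \eqref{CL} for $\bm S_j$ up to a delayed residual that tends to zero in $C^\infty$. Lemma \ref{newton} removes this residual, with $\Lambda$ independent of $j$.
\end{proof}

\subsection{Well posedness near an oscillating approximate solution}

A family of smooth functions indexed by $\eps\to0$ is \emph{moderate} if each of its $C^m$ norms is bounded by some power of $1/\eps$. It is \emph{negligible} if each of these norms is $O(\eps^M)$ for every $M$.

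\begin{theorem}\label{realize}
Let $\bm y_a^\eps$ be a moderate family that equals $\bm y^*$ on a fixed initial interval. Let $p_a^\eps$ and $\bm g^\eps$ be smooth, with $\int_\Gamma\bm g^\eps\cdot\bm n=0$. Suppose that
\[
\partial_t\bm y_a^\eps+(\bm y_a^\eps\cdot\nabla)\bm y_a^\eps-\Delta\bm y_a^\eps+\nabla p_a^\eps,\qquad\dv\bm y_a^\eps,\qquad\bm g^\eps-\bm y_a^\eps|_\Gamma
\]
are negligible and delayed. Suppose also that there are smooth fields $\bm\xi^\eps$ and a constant $C_0$, independent of $\eps$, such that
\begin{equation}\label{structure}
|\nabla\bm\xi^\eps|\le C_0,\qquad
|\bm y_a^\eps-\eps\,\partial_t\bm\xi^\eps|\le\frac\kappa\delta+C_0,\qquad
|\bm y_a^\eps|+\delta|\nabla\bm y_a^\eps|\le\frac{C_0}\eps .
\end{equation}
Then for small $\eps$ there is a flow $\bm y^\eps$ with trace $\bm g^\eps$ such that $\bm y^\eps-\bm y_a^\eps$ is negligible.
\end{theorem}

No smallness of $C_0$ is required. This is what allows us to apply the theorem repeatedly.

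\begin{proof}
After adding a negligible solution of a stationary Stokes problem, we may assume that $\dv\bm y_a^\eps=0$ and $\bm y_a^\eps|_\Gamma=\bm g^\eps$. Set $\mathcal B\bm v=(\bm y_a^\eps\cdot\nabla)\bm v+(\bm v\cdot\nabla)\bm y_a^\eps$. By Lemma \ref{newton}, it suffices to prove \eqref{Lambda} with $\Lambda=C/\eps$.

Let $\bm v\in\bm W$ solve \eqref{lin}, and let $\|\cdot\|_t$ be the norm of $L^2((0,t)\times\Omega)$. The last bound in \eqref{structure} and Hardy's inequality give $\|\mathcal B\bm v\|\le C\eps^{-1}\|\nabla\bm v\|$. Testing with $\partial_t\bm v$, we obtain
\begin{equation}\label{dt}
\eps\|\partial_t\bm v\|_t\le\eps\|\bm f\|_t+C\|\nabla\bm v\|_t .
\end{equation}
Testing with $\bm v$, we obtain
\[
\tfrac12\|\bm v(t)\|^2+\|\nabla\bm v\|_t^2=\int_0^t(\bm f,\bm v)-\int_0^t((\bm v\cdot\nabla)\bm y_a^\eps,\bm v).
\]
Write $\bm y_a^\eps=\eps\partial_t\bm\xi^\eps+\bm r$. Integration by parts in space gives
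\[
|((\bm v\cdot\nabla)\bm r,\bm v)|=|((\bm v\cdot\nabla)\bm v,\bm r)|\le\tfrac14\|\nabla\bm v\|^2+C\|\bm v\|\|\nabla\bm v\| .
\]
Integration by parts in time and \eqref{dt} give
\begin{align*}
\Big|\eps\int_0^t((\bm v\cdot\nabla)\partial_t\bm\xi^\eps,\bm v)\Big|
&\le C\eps\|\bm v(t)\|^2+C\eps\|\partial_t\bm v\|_t\|\bm v\|_t\\
&\le C\eps\|\bm v(t)\|^2+C\big(\|\bm f\|_t+\|\nabla\bm v\|_t\big)\|\bm v\|_t .
\end{align*}
For small $\eps$, Young's inequality yields
\[
\|\bm v(t)\|^2+\|\nabla\bm v\|_t^2\le C\|\bm f\|_t^2+C\|\bm v\|_t^2 .
\]
By Gronwall's lemma, $\|\nabla\bm v\|_T\le C\|\bm f\|_T$ with $C$ independent of $\eps$. The estimate \eqref{Lambda} for the Stokes system now gives $\|\bm v\|_{\bm W}\le C\|\bm f-\mathcal B\bm v\|_T\le C\eps^{-1}\|\bm f\|_T$.
\end{proof}

\section{Boundary Layer Formulation}\label{sec:layers}

We use the fast variables $z\ge0$ and $\theta\in\T=\R/2\pi\mathbb Z$. The mean in $\theta$ is $\av f$, and $\widetilde f=f-\av f$. A \emph{profile} is a smooth function of $(t,x,z,\theta)$ that is supported in the collar with respect to $x$ and decreases rapidly in $z$ together with all its derivatives. In the collar, $\bm U^\tau=\bm U-(\bm U\cdot\bm N)\bm N$ is the tangential part of $\bm U$. We write $\nabla_\Gamma$ and $\dv_\Gamma$ for the surface gradient and divergence, and $\nabla_{\bm a}\bm b$ for the covariant derivative on $\Gamma$. If $\bm U\cdot\bm N=0$ in the collar, then $\dv\bm U=\dv_\Gamma\bm U$ on $\Gamma$.

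We shall construct formal series in $\eps$. After the fast variables are substituted, the $j$th velocity term is $O(\eps^{j-2m})$ in $C^m(\overline Q)$. To \emph{sum} such a series means to truncate it at an order $J(\eps)\to\infty$. We let $J(\eps)$ grow so slowly that, for all fixed $J$ and $m$, the terms of index greater than $J$ contribute $O(\eps^{J-2m})$ in $C^m$. The pressure is treated in the same way. The sum is moderate, and equations that hold at every formal order hold for it up to negligible errors.

The next lemma gives the flux condition needed in both constructions.

\begin{lemma}\label{flux}
Let $j\ge0$, and let $\bm U_{-1},\dots,\bm U_{j-1}$ be profiles that do not depend on $\theta$. Put $\bm U_{-2}=0$ and $\nu_i=\int_z^\infty\dv_x\bm U_{i-1}\,dz'$. If $\bm U_i\cdot\bm N=\nu_i$ for $-1\le i<j$, then $\int_\Gamma\nu_j|_{z=0}=0$.
\end{lemma}

\begin{proof}
Substitute $z=\delta/\eps$ in $\sum_{i<j}\eps^i\bm U_i+\eps^j\nu_j\bm N$. The divergence of this field is $\eps^j\dv_x(\nu_j\bm N)$, whose integral over $\Omega$ is $O(\eps^{j+1})$. Hence $\sum_{i\le j}\eps^i\int_\Gamma\nu_i|_{z=0}=O(\eps^{j+1})$, and every coefficient vanishes.
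\end{proof}

\subsection{Traveling waves on the wall}

Let $\bm e$ be a unit vector orthogonal to $\bm N$, let $k\in[\frac12,2]$, and set $D=\bm N\partial_z+k\bm e\,\partial_\theta$. For $a\in\R$, consider the following problem on $(0,\infty)\times\T$:
\begin{equation}\label{cell}
-\partial_\theta\bm U+(\bm U\cdot D)\bm U-(D\cdot D)\bm U+DP=0,\qquad D\cdot\bm U=0,\qquad\widetilde{\bm U}|_{z=0}=a\cos\theta\,\bm e .
\end{equation}
The mean $\av{\bm U}$ is not prescribed at $z=0$. We use components in the frame $\bm e,\bm N$, completed by $\bm e\times\bm N$ if $d=3$, so that the problem depends only on $a$ and $k$. For $\rho>0$, let $E^m$ be the space of functions $f$ with $e^{\rho z}f\in H^m((0,\infty)\times\T)$. Let $\widetilde H^s(\T)$ be the space of functions in $H^s(\T)$ with mean zero.

\begin{lemma}\label{celllemma}
There are $\rho,a_0>0$ and solutions $(\bm U,P)$ of \eqref{cell}, for $|a|\le a_0$ and $k\in[\frac12,2]$, with the following properties.
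\begin{enumerate}
\item[(i)] They depend smoothly on $(a,k)$ in every $E^m$, vanish for $a=0$, and satisfy $\bm U\cdot\bm N=0$ at $z=0$.
\item[(ii)] For every $m\ge0$, the linearization at $(\bm U,P)$ of the three left sides of \eqref{cell} is an isomorphism from $E^{m+2}\times E^{m+1}$ onto $E^m\times E^{m+1}\times\widetilde H^{m+3/2}(\T)$.
\item[(iii)] $\int_0^\infty\av{\bm U}\,dz=a^2G(a,k)\,\bm e$, where $G$ is smooth and positive.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (ii) at $\bm U=0$, where the mean and the mean free parts decouple.

Mean free functions satisfy Poincar\'e's inequality. On them the divergence has a bounded right inverse with zero trace, obtained by solving on each $(j,j+1)\times\T$. Since $\partial_\theta$ is skew, the Lax--Milgram lemma and local regularity for the Stokes system give the isomorphism for $m=0$ without weight. Conjugation by $e^{\rho z}$ changes the operator by $O(\rho)$. Thus the isomorphism persists for a small $\rho>0$, uniformly in $k$. Local regularity extends it to every $m$.

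For the means, with right sides $\bm F$ and $h$, the equations are
\[
-\partial_z^2\av{\bm U}+\bm N\partial_z\av P=\av{\bm F},\qquad\partial_z\av{\bm U}\cdot\bm N=\av h .
\]
They are solved uniquely by integrating from $z=\infty$, an operation that maps $E^m$ into $E^{m+1}$ for functions of $z$.

The implicit function theorem in $E^2\times E^1$ now gives solutions for small $a$, with invertible linearization. They have the form $\bm U=u\bm e+v\bm N$, because the same argument applies to fields of this form. The convection term and its linearization map $E^{m+2}$ into $E^{m+1}$. Bootstrapping therefore gives $(\bm U,P)\in E^m$ for all $m$, and it gives (ii). The implicit function theorem at each level $m$ gives smooth dependence on $(a,k)$. Since $\partial_z\av v=0$ and $v$ decays, we have $\av v=0$. This proves (i).

The mean of the $\bm e$ component of \eqref{cell} gives $\partial_z\av u=\av{uv}$. Hence
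\[
\int_0^\infty\av u\,dz=-\int_0^\infty z\av{uv}\,dz=a^2G(a,k)
\]
with $G$ smooth. To first order in $a$, we have $u=a\re(f'e^{i\theta})$ and $v=a\re(-ikfe^{i\theta})$, where
\[
f(z)=\frac{e^{-kz}-e^{-\mu z}}{\mu-k},\qquad\mu=\alpha+i\beta,\quad\mu^2=k^2-i,\quad\alpha>0 .
\]
Here $\alpha^2-\beta^2=k^2$, $2\alpha\beta=-1$ and $|\mu\pm k|^2=2\alpha(\alpha\pm k)$. It follows that
\begin{align*}
G(0,k)&=\frac k2\int_0^\infty z\im(f'\bar f)\,dz
=\frac{k}{2|\mu-k|^2}\Big(\im\frac{\mu-k}{(\mu+k)^2}-\frac\beta{4\alpha^2}\Big)\\
&=\frac{k}{4\alpha(\alpha-k)}\Big(\frac{\beta(2k-\alpha)}{2\alpha^2(\alpha+k)}-\frac\beta{4\alpha^2}\Big)
=\frac{3k}{32\alpha^4(\alpha+k)}>0 .
\end{align*}
Decreasing $a_0$ gives (iii).
\end{proof}

\begin{lemma}\label{pump}
There is $b_0>0$, depending only on $\Omega$, with the following property. Let $\psi\in C^\infty(\Gamma)$, and let $b$ be a smooth delayed function on $[0,T]\times\Gamma$. Suppose that $|b|\le b_0$ and that $\frac12<|\nabla_\Gamma\psi|<2$ on $\supp b$. Then for every flow $\bm y$ there are flows $\bm y^\eps$, defined for small $\eps$, such that
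\begin{equation}\label{pumptrace}
\bm y^\eps\cdot\bm n=\bm y\cdot\bm n-\dv_\Gamma(b^2\nabla_\Gamma\psi)\quad\text{on }\Gamma .
\end{equation}
The traces of $\bm y^\eps$ and $\bm y$ agree outside $\supp b$. Moreover, $\bm y^\eps\to\bm y$ with all derivatives, uniformly on compact subsets of $[0,T]\times\Omega$.
\end{lemma}

\begin{proof}
Extend $\psi$ and $b$ to be constant along normals. Multiply $b$ by a cutoff in $\delta$ that equals one near $\Gamma$ and is so narrow that $k=|\nabla\psi|\in(\frac12,2)$ on $\supp b$. Near this support, $\bm e=\nabla\psi/k$ is a unit vector orthogonal to $\bm N$. For small $b_0$, the equation $a\sqrt{G(a,k)}=b\sqrt k$ defines a smooth function $a(t,x)$ with $|a|\le C|b|$.

We look for a formal solution
\[
\sum_{j\ge0}\eps^j\bm Y_j(t,x)+\sum_{j\ge-1}\eps^j\bm U_j(t,x,z,\theta),\qquad z=\frac\delta\eps,\quad\theta=\frac\psi\eps-\frac t{\eps^2},
\]
with $\bm Y_0=\bm y$ and pressure $\sum_{j\ge0}\eps^jp_j+\sum_{j\ge-1}\eps^{j-1}P_j$. The profiles $\bm U_j,P_j$ will be smooth functions of $(t,x)$ with values in every $E^m$, supported in $\supp b$. On profiles, $\nabla$ acts as $\nabla_x+\eps^{-1}D$ and $\partial_t$ acts as $\partial_t-\eps^{-2}\partial_\theta$. We set the terms without a profile and the terms containing a profile equal to zero separately.

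The terms without a profile give, for $j\ge1$,
\begin{equation}\label{outerA}
(\partial_t-\Delta)\bm Y_j+(\bm y\cdot\nabla)\bm Y_j+(\bm Y_j\cdot\nabla)\bm y+\nabla p_j=-\sum_{0<i<j}(\bm Y_i\cdot\nabla)\bm Y_{j-i},\qquad\dv\bm Y_j=0 .
\end{equation}
The leading profile equations are those of \eqref{cell}. We let $(\bm U_{-1},P_{-1})$ be the solution from Lemma \ref{celllemma} with parameters $a(t,x)$ and $k(x)$. Then
\begin{equation}\label{current}
\int_0^\infty\av{\bm U_{-1}}\,dz=b^2\nabla\psi .
\end{equation}
For $j\ge0$, the momentum equation at order $\eps^{j-2}$ and the divergence equation at order $\eps^{j-1}$ read
\begin{equation}\label{innerA}
\mathcal A(\bm U_j,P_j)=\bm F_j,\qquad D\cdot\bm U_j=-\dv_x\bm U_{j-1}.
\end{equation}
Here $\mathcal A$ is the linearization of the first equation of \eqref{cell} at $\bm U_{-1}$. The term $\bm F_j$ is determined by $\bm Y_0,\dots,\bm Y_j$ and by the profiles of index less than $j$. Each of its summands contains one of these profiles or a derivative of one.

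The mean of the second equation in \eqref{innerA} forces
\[
\av{\bm U_j}\cdot\bm N=\nu_j:=\int_z^\infty\dv_x\av{\bm U_{j-1}}\,dz' .
\]
Thus $\nu_j$ is known before $\bm Y_j$ is chosen. For $j\ge1$, we first solve \eqref{outerA} with zero initial value and with $\bm Y_j=-\nu_j|_{z=0}\,\bm N$ on $\Gamma$. The flux condition holds by Lemma \ref{flux}, applied to the $\av{\bm U_i}$. For $j\ge0$, we then solve \eqref{innerA} with $\widetilde{\bm U}_j|_{z=0}=0$ by Lemma \ref{celllemma}(ii). The variables $(t,x)$ are parameters in this problem, so the support condition is preserved. This defines all the terms, and all velocity terms except $\bm Y_0$ are delayed.

By \eqref{current}, $\nu_0|_{z=0}=\dv_\Gamma(b^2\nabla_\Gamma\psi)$ on $\Gamma$. The normal trace vanishes at every order other than $\eps^0$. Hence the sum $\bm y_a^\eps$ satisfies \eqref{pumptrace}, and its trace equals that of $\bm y$ outside $\supp b$. Also,
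\[
\eps^{-1}|\bm U_{-1}|\le Cb_0\,\eps^{-1}e^{-\rho\delta/\eps}\le C'b_0/\delta ,
\]
where $C'$ does not depend on $\bm y$, $\psi$ or $b$. Choose $b_0$ so that $C'b_0\le\kappa$. The remaining terms of the sum are bounded uniformly in $\eps$, so \eqref{structure} holds with $\bm\xi^\eps=0$. We apply Theorem \ref{realize} with $\bm g^\eps=\bm y_a^\eps|_\Gamma$. The convergence follows because the profiles are negligible away from $\Gamma$.
\end{proof}

Repeating this construction removes a normal velocity of any size.

\begin{theorem}\label{seal}
Let $O\subset\Gamma$ be open. Let $\bm y$ be a flow with $\bm y\cdot\bm n=\dv_\Gamma\bm q$, where $\bm q$ is a smooth delayed tangential field with compact support in $[0,T]\times O$. Then there is a sequence of flows $\bm y_j$ with
\[
\bm y_j\cdot\bm n=0\ \text{ on }\Gamma,\qquad\bm y_j=\bm y\ \text{ on }\Gamma\setminus O,
\]
that converges to $\bm y$ with all derivatives, uniformly on compact subsets of $[0,T]\times\Omega$.
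\end{theorem}

\begin{proof}
Near each point of $\Gamma$ there are coordinates whose gradients have length in $(\frac12,2)$. By a partition of unity, $\bm q$ is a finite sum of terms $f\nabla_\Gamma\psi$, where $f$ is delayed and has compact support in $[0,T]\times(O\cap\{\frac12<|\nabla_\Gamma\psi|<2\})$. Take a function $\chi$ of the same kind that equals one on $\supp f$. Then
\begin{equation}\label{squares}
f=\Big(\frac{\chi+f}2\Big)^2-\Big(\frac{\chi-f}2\Big)^2 .
\end{equation}
We absorb the minus sign by replacing $\psi$ with $-\psi$, and we divide each term into many equal parts. This gives a finite sum $\bm q=\sum_ib_i^2\nabla_\Gamma\psi_i$ in which every term satisfies the hypotheses of Lemma \ref{pump}. These hypotheses do not involve the flow. We can therefore apply the lemma to the terms in succession, choosing each $\eps$ after the preceding flow has been fixed. On a given compact set, the total change in a given number of derivatives can be made as small as we wish.
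\end{proof}

\subsection{Oscillations in time}

We now take $\theta=t/\eps^2$, and we denote $\partial_\theta$ by a prime. The data are the following.
\begin{itemize}
\item A smooth delayed function $\varphi(t,x,\theta)$ that is harmonic in $x\in\Omega$, with $\av\varphi=0$.
\item A function $\chi\in C^\infty(\Gamma)$ such that $\partial_{\bm n}\varphi=0$ on a fixed neighborhood of $\supp\chi$.
\item A smooth delayed complex tangential field $\bm w(t,x)$ on $\Gamma$, supported in $\supp\chi$, with $|\bm w|\le\kappa$.
\end{itemize}
We define the displacement $\bm\xi$, the Stokes drift $\bm S$ and the streaming term $\bm R$ by
\begin{equation}\label{defSR}
\bm\xi=\nabla\varphi,\qquad\bm S=\av{(\bm\xi\cdot\nabla)\bm\xi'},\qquad
\bm R(\bm w)=\tfrac14\re\big(\nabla_{\overline{\bm w}}\bm w+(2+i)\,\overline{\bm w}\,\dv_\Gamma\bm w\big).
\end{equation}
Only three cases are needed:
\[
\text{(a) }\chi=0;\qquad\text{(b) }\varphi=0;\qquad\text{(c) }\varphi=\varphi_0(t,x)\sin\theta\text{ and }\bm w\text{ is real}.
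\]
In cases (b) and (c) we have $\bm S=0$.

\begin{theorem}\label{vibrate}
Assume (a), (b) or (c), and let $\bm y$ be an $\bm S$-flow. For small $\eps$ there are flows $\bm y^\eps$ such that, with $\theta=t/\eps^2$,
\begin{subequations}\label{vibtrace}
\begin{align}
\bm y^\eps\cdot\bm n&=(\bm y+\eps^{-1}\bm\xi')\cdot\bm n&&\text{on }\Gamma,\label{vibn}\\
\bm y^\eps&=\bm y+\eps^{-1}\big(\bm\xi'+\re(\bm we^{i\theta})\big)+\bm R(\bm w)&&\text{on }\{\chi=1\}.\label{vibt}
\end{align}
\end{subequations}
Suppose in addition that the trajectories of $\bm y+\bm S$ starting in a compact set $K\subset\Omega$ stay in $\Omega$ for $0\le t\le T$. Then so do those of $\bm y^\eps$ for small $\eps$, and the particle maps of $\bm y^\eps$ converge to those of $\bm y+\bm S$ in every $C^m(K)$, uniformly in $t$.
\end{theorem}

\begin{proof}
Extend $\chi$ and $\bm w$ to be constant along normals, and multiply them by a cutoff in $\delta$ with values in $[0,1]$ that equals one near $\Gamma$. We look for a formal solution
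\[
\eps^{-1}\bm\xi'+\sum_{j\ge0}\eps^j\bm Y_j(t,x,\theta)+\sum_{j\ge-1}\eps^j\bm U_j(t,x,z,\theta),\qquad z=\delta/\eps,
\]
with $\dv\bm Y_j=0$ and $\av{\bm Y_0}=\bm y$. The profiles will be supported in $\supp\chi$.

\emph{The interior equations.} We write $\equiv$ for equality modulo gradients of smooth functions of $(t,x,\theta)$. These gradients determine the interior pressure. Since $\bm\xi'$ is a gradient, \eqref{Lie} shows that the terms without a profile give, at order $\eps^{j-2}$,
\begin{equation}\label{Ej}
\bm Y_j'+\Lie_{\bm\xi'}\bm Y_{j-1}+\bm H_{j-2}\equiv0,\qquad
\bm H_j=(\partial_t-\Delta)\bm Y_j+\sum_{i=0}^j\Lie_{\bm Y_i}\bm Y_{j-i}.
\end{equation}
Here $\bm Y_j=\bm H_j=0$ for $j<0$. Integration by parts in $\theta$ gives $\av{\Lie_{\bm\xi'}\bm Y_{j+1}}=-\av{\Lie_{\bm\xi}\bm Y_{j+1}'}$. Consequently, if \eqref{Ej} holds with index $j+1$, the mean of \eqref{Ej} with index $j+2$ is equivalent to
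\begin{equation}\label{Mj}
\av{\bm H_j+\Lie_{\bm\xi}\Lie_{\bm\xi'}\bm Y_j+\Lie_{\bm\xi}\bm H_{j-1}}\equiv0 .
\end{equation}
On fields independent of $\theta$, we have $\av{\Lie_{\bm\xi}\Lie_{\bm\xi'}}=-\av{\Lie_{\bm\xi'}\Lie_{\bm\xi}}$. By \eqref{Lie}, this operator equals $\frac12\Lie_{\av{[\bm\xi,\bm\xi']}}=\Lie_{\bm S}$.

For $j=0$, \eqref{Ej} says that $\widetilde{\bm Y}_0$ is a gradient. Then \eqref{Mj} with $j=0$ reduces to \eqref{CL}, which holds by assumption. For $j\ge1$, \eqref{Mj} has the form
\begin{equation}\label{meanj}
(\partial_t-\Delta)\av{\bm Y_j}+\Lie_{\bm y+\bm S}\av{\bm Y_j}+\Lie_{\av{\bm Y_j}}\bm y\equiv\bm f_j ,
\end{equation}
where $\bm f_j$ is determined by $\bm Y_0,\dots,\bm Y_{j-1}$ and $\widetilde{\bm Y}_j$.

\emph{The layer equations.} We use the layer pressure $\sum_{j\ge0}\eps^{j-1}P_j$ and start from
\[
\bm U_{-1}=\re\big(\bm wE(z)e^{i\theta}\big),\qquad E(z)=e^{-\lambda z},\qquad\lambda=(1+i)/\sqrt2 .
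\]
This profile is tangential, has mean zero, and solves $(\partial_\theta-\partial_z^2)\bm U_{-1}=0$. Near $\supp\chi$ we have $\bm\xi'\cdot\bm N=\delta h$ with $h(t,x,\theta)$ smooth. In products with $z$-derivatives of profiles, we therefore replace $\eps^{-1}\bm\xi'\cdot\bm N$ by $zh$. Put $\nu_j=\bm U_j\cdot\bm N$. For $j\ge0$, the divergence equation at order $\eps^{j-1}$ and the momentum equation at order $\eps^{j-2}$ become
\begin{align}
\partial_z\nu_j&=-\dv_x\bm U_{j-1},\label{divB}\\
(\partial_\theta-\partial_z^2)\bm U_j+\bm N\partial_zP_j&=-(\bm Y_j\cdot\bm N+\nu_j)\,\partial_z\bm U_{-1}+\bm F_j .\label{innerB}
\end{align}
The profile $\bm F_j$ is determined by the terms of index less than $j$.

\emph{The induction.} Suppose that the terms of index less than $j$ are known and satisfy \eqref{Ej}, \eqref{Mj}, \eqref{divB} and \eqref{innerB}. We determine the terms of index $j$ in the following order.
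\begin{enumerate}
\item Integrate \eqref{divB} from infinity to obtain $\nu_j$. By Lemma \ref{flux}, $\int_\Gamma\nu_j|_{z=0}=0$ for every $\theta$.
\item The mean of \eqref{Ej} holds, trivially for $j\le1$ and by \eqref{Mj} with index $j-2$ otherwise. Integration in $\theta$ determines $\widetilde{\bm Y}_j$ up to a gradient. Fix this gradient by the Neumann problem that expresses $\dv\widetilde{\bm Y}_j=0$ in $\Omega$ and $\widetilde{\bm Y}_j\cdot\bm N=-\widetilde\nu_j|_{z=0}$ on $\Gamma$. It is solvable by (1).
\item The mean of the right side of \eqref{innerB} does not involve $\av{\bm Y_j}$, because $\av{\bm U_{-1}}=0$. Integrate its tangential part twice from infinity to obtain $\av{\bm U_j^\tau}$.
\item If $j\ge1$, solve \eqref{meanj} for a divergence free field with zero initial value and with $\av{\bm Y_j}=-\av{\bm U_j}|_{z=0}$ on $\Gamma$. The flux condition holds by (1).
\item Solve the mean free tangential part of \eqref{innerB} with $\widetilde{\bm U}_j^\tau|_{z=0}=-\chi\widetilde{\bm Y}_j^\tau$. The solution is a profile, since the Dirichlet Green function of $il-\partial_z^2$ is bounded by $Ce^{-|z-z'|/\sqrt2}$, uniformly for integers $l\ne0$.
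\item Integrate the normal part of \eqref{innerB} from infinity to obtain $P_j$.
\end{enumerate}
All the velocity terms except $\av{\bm Y_0}$ are delayed. Since $\av{\nu_0}=0$, the normal trace of the series is \eqref{vibn}. On $\{\chi=1\}$ its trace is \eqref{vibt}, with $\av{\bm U_0^\tau}|_{z=0}$ in place of $\bm R(\bm w)$.

\emph{The streaming term.} We show that these two fields agree. In case (a) there is nothing to prove. In the other cases, on $\Gamma$ near $\supp\chi$ we have $\bm\xi'=\bm A\cos\theta$, with $\bm A=0$ or $\bm A=\nabla_\Gamma\varphi_0$. Since $\dv\bm\xi'=0$, we have $h=-\cos\theta\,\dv_\Gamma\bm A$ there. The normal velocity of order one in the layer is thus
\[
v:=zh+\bm Y_0\cdot\bm N+\nu_0=\bm y\cdot\bm N-\re\Big[\Big(z\dv_\Gamma\bm A+\frac{1-E}\lambda\dv_\Gamma\bm w\Big)e^{i\theta}\Big].
\]
The viscous terms in $\bm F_0$ are linear in $\bm U_{-1}$ and have mean zero. For $x\in\Gamma$, the mean tangential part of \eqref{innerB} with $j=0$ is therefore
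\begin{align*}
\partial_z^2\av{\bm U_0^\tau}
&=\av{\nabla_{\bm U_{-1}}\bm U_{-1}+\nabla_{\bm\xi'}\bm U_{-1}+\nabla_{\bm U_{-1}}\bm\xi'+v\,\partial_z\bm U_{-1}}\\
&=\frac12\re\Big[|E|^2\nabla_{\overline{\bm w}}\bm w+E(\nabla_{\bm A}\bm w+\nabla_{\bm w}\bm A)
+\Big(z\dv_\Gamma\bm A+\frac{1-E}\lambda\dv_\Gamma\bm w\Big)\bar\lambda\bar E\,\overline{\bm w}\Big].
\end{align*}
The value $\av{\bm U_0^\tau}|_{z=0}$ is the integral of $z$ times this expression. We have
\[
\int_0^\infty z|E|^2=\frac12,\quad\int_0^\infty zE=-i,\quad\int_0^\infty z^2\bar\lambda\bar E=2i,\quad\int_0^\infty z\,\frac{1-E}\lambda\,\bar\lambda\bar E=1+\frac i2 .
\]
The terms containing $\bm A$ vanish in case (b) and are purely imaginary in case (c). The remaining terms give $\bm R(\bm w)$.

\emph{The exact solution.} Sum the series, and set $\bm\xi^\eps(t,x)=\bm\xi(t,x,t/\eps^2)$. Then $\eps\partial_t\bm\xi^\eps=\eps^{-1}\bm\xi'+O(\eps)$. Also $\eps^{-1}|\bm U_{-1}|\le\kappa/\delta$, because $ze^{-z/\sqrt2}\le1$. Hence \eqref{structure} holds. The trace of the sum has zero total flux by \eqref{vibn}. Theorem \ref{realize} gives flows $\bm y^\eps$ that satisfy \eqref{vibtrace}.

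\emph{The particles.} In this paragraph, $O(\eps)$ refers to all spatial derivatives on compact subsets of $\Omega$, uniformly in $t$. We have $\bm y^\eps=\eps^{-1}\bm\xi'+\bm Y_0+O(\eps)$. Let $\bm\zeta$ be the mean free solution of
\[
\bm\zeta'=(\bm\xi\cdot\nabla)\bm\xi'-\bm S+\widetilde{\bm Y}_0 ,
\]
and put $\Xi_t=\mathrm{id}+\eps\bm\xi+\eps^2\bm\zeta$, evaluated at $\theta=t/\eps^2$. Then $\Xi_0=\mathrm{id}$ and $\Xi_t=\mathrm{id}+O(\eps)$. Taylor's formula gives
\[
\bm y^\eps\circ\Xi_t-\partial_t\Xi_t=(\bm\xi\cdot\nabla)\bm\xi'+\bm Y_0-\bm\zeta'+O(\eps)=\bm y+\bm S+O(\eps).
\]
The trajectories of $\bm y^\eps$ are therefore the images under $\Xi_t$ of the trajectories of a field $\bm y+\bm S+O(\eps)$. Continuous dependence for ordinary differential equations and their variational equations finishes the proof.
\end{proof}

\section{Controllability analysis}\label{sec:control}

\subsection{Main result}

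\begin{theorem}\label{main}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded connected open set with smooth boundary, and let $\Gamma_0\subset\Gamma$ be nonempty and open. Let $T>0$, let $\bm y_0$ be admissible, and let $(\Phi_t)_{0\le t\le T}$ be an incompressible motion. For every compact $K\subset\Omega$, every integer $m\ge0$ and every $\eta>0$, there is a control
\[
\bm u\in C_c^\infty((0,T]\times\Gamma_0;\R^d),\qquad\bm u\cdot\bm n=0,
\]
such that \eqref{NS} has a smooth solution on $[0,T]\times\overline\Omega$ whose particle map satisfies
\begin{equation}\label{goal}
\max_{0\le t\le T}\|X_t-\Phi_t\|_{C^m(K)}<\eta .
\end{equation}
\end{theorem}

In general $K$ cannot be replaced by $\overline\Omega$, since particles on $\Gamma\setminus\Gamma_0$ do not move. On the other hand, $\Omega\setminus K$ can have arbitrarily small measure, and $X_t$ maps $\Omega$ onto itself. This gives the following global statement.

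\begin{corollary}\label{Lp}
For every $1\le r<\infty$, the control in Theorem \ref{main} can be chosen so that $\max_t\|X_t-\Phi_t\|_{L^r(\Omega)}<\eta$.
\end{corollary}

\subsection{Preliminary material}

We need to know that there are enough drifts and enough streaming terms. The first lemma uses Calder\'on's harmonic exponentials \cite{Cal}.

\begin{lemma}\label{drifts}
Let $\bm S$ be a smooth delayed field on $\overline Q$ with $\dv\bm S=0$ and $\bm S\cdot\bm n=0$ on $\Gamma$. Then $\bm S$ is the limit in $C^\infty(\overline Q)$ of a delayed sequence of drifts \eqref{defSR} whose potentials $\varphi$ are harmonic in all of $\R^d$.
\end{lemma}

\begin{proof}
Extend $\bm S$ smoothly, with compact support in a large ball $B\supset\overline\Omega$. On each component of $B\setminus\overline\Omega$, the divergence of the extension has integral zero and vanishes to infinite order at the boundary. Bogovski\u\i's operator is a right inverse of the divergence that maps the mean free functions of $H_0^l$ into $\bm H_0^{l+1}$ for every $l$ \cite[Section III.3]{Gal}. We use it to make the extension divergence free. The result is smooth, delayed and compactly supported, so it has integral zero.

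Expand this field in a Fourier series on a large cube. The partial sums converge in $C^\infty$. They are combinations, with smooth delayed coefficients, of the fields $\bm l\,e^{i\bm k\cdot x}$, where $\bm k,\bm l\in\R^d$, $\bm k\cdot\bm l=0$ and $|\bm l|=|\bm k|\ne0$. The functions $\phi_\pm=e^{(i\bm k\pm\bm l)\cdot x/2}$ are harmonic, and
\[
[\nabla\phi_-,\nabla\phi_+]=-\tfrac12|\bm k|^2\,\bm l\,e^{i\bm k\cdot x}.
\]
Taking real and imaginary parts, we write each partial sum as $\sum_{j=1}^Jc_j(t)[\nabla\phi_j,\nabla\psi_j]$, with $\phi_j,\psi_j$ real and harmonic in $\R^d$. Let $c_0(t)$ be smooth, delayed and equal to one on the supports of all $c_j$. The partial sum is then the drift of
\[
\varphi=\sum_{j=1}^J\Big(\frac{2c_j(t)}j\,\phi_j\sin j\theta-c_0(t)\,\psi_j\cos j\theta\Big).\qedhere
\]
\end{proof}

Fix nonempty open sets $O',O\subset\Gamma$ with $\overline{O'}\subset O$ and $\overline O\subset\Gamma_0$. Define
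\[
\mathscr H=\{\phi\in C^\infty(\overline\Omega):\ \Delta\phi=0,\ \ \partial_{\bm n}\phi=\dv_\Gamma\bm q\text{ for some tangential }\bm q\in C_c^\infty(O')\}.
\]
Let $\mathscr K$ be the space of Killing fields of $\Gamma$, that is, of tangential fields whose symmetric covariant derivative $\operatorname{Def}\bm Z$ vanishes. The operator $\operatorname{Def}$ has injective symbol. Hence $\mathscr K$ is finite dimensional, and every distributional solution of $\operatorname{Def}\bm Z=0$ is smooth. Let $\Pi$ be the orthogonal projection of $\bm L^2(\Gamma)$ onto $\mathscr K$, extended linearly to complex fields.

\begin{lemma}\label{runge}
The space $\mathscr H|_\Gamma+C_c^\infty(O)$ is dense in $C^\infty(\Gamma)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a distribution on $\Gamma$ that annihilates this space. Since $1\in\mathscr H$, there is a harmonic function $f$ in $\Omega$ with Neumann datum $\sigma$, defined by transposition. The datum vanishes on $O$, so $f$ is smooth up to $O$. Every tangential $\bm q\in C_c^\infty(O')$ corresponds to some $\phi\in\mathscr H$, and Green's formula gives $\int_\Gamma f\dv_\Gamma\bm q=\sigma(\phi)=0$. Thus $f$ is locally constant on $O'$ and has zero normal derivative there. By unique continuation, $f$ is constant in $\Omega$. Hence $\sigma=0$, and the Hahn--Banach theorem gives the result.
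\end{proof}

\begin{lemma}\label{standing}
Every smooth tangential field $\bm g$ with $\Pi\bm g=0$ is a limit in $C^\infty(\Gamma)$ of fields
\[
\sum_{j=1}^J\bm R(\nabla_\Gamma\phi_j)+\bm g_O,\qquad\phi_j\in\mathscr H,\quad\bm g_O\in C_c^\infty(O)\text{ tangential}.
\]
\end{lemma}

\begin{proof}
These fields form a convex cone. By the Hahn--Banach theorem, it suffices to show that every tangential distribution $\bm Z$ that is nonnegative on the cone belongs to $\mathscr K$.

Such a $\bm Z$ vanishes on $O$. Since $\bm R$ is local, Lemma \ref{runge} gives $\bm Z(\bm R(\nabla_\Gamma\phi))\ge0$ for every real $\phi\in C^\infty(\Gamma)$. For a symmetric tangential tensor field $M$, put
\[
\mathcal TM=\tfrac12\dv_\Gamma M-\tfrac18\nabla_\Gamma\operatorname{tr}M,\qquad M_\phi=\nabla_\Gamma\phi\otimes\nabla_\Gamma\phi .
\]
Then
\[
\bm R(\nabla_\Gamma\phi)=\tfrac18\nabla_\Gamma|\nabla_\Gamma\phi|^2+\tfrac12(\Delta_\Gamma\phi)\nabla_\Gamma\phi=\mathcal TM_\phi .
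\]
For smooth $f,\psi$ and $s>0$, we have $M_{f\cos s\psi}+M_{f\sin s\psi}=s^2f^2M_\psi+M_f$. Letting $s\to\infty$ gives
\[
\bm Z(\mathcal T(f^2M_\psi))\ge0 .
\]

Let $x_1,\dots,x_d$ be any orthonormal coordinates of $\R^d$. Then $\sum_iM_{x_i}$ is the metric $I$ of $\Gamma$, and $\mathcal TI=0$. Given a smooth $h$, use the last inequality with $\psi=x_1$ and $f^2=1+sh$, and with $\psi=x_i$ and $f=1$ for $i\ge2$. Adding gives $s\bm Z(\mathcal T(hM_{x_1}))\ge0$ for small $s$ of either sign. Hence $\bm Z(\mathcal T(hM_{x_1}))=0$.

As $h$ and the direction of $x_1$ vary, the tensors $hM_{x_1}$ span all smooth symmetric tangential tensor fields. Therefore $\mathcal T^*\bm Z=0$, that is,
\[
\operatorname{Def}\bm Z=\tfrac14(\dv_\Gamma\bm Z)I .
\]
Since $\operatorname{tr}I=d-1\le2$, taking the trace gives $\dv_\Gamma\bm Z=0$. Thus $\operatorname{Def}\bm Z=0$.
\end{proof}

\begin{lemma}\label{killing}
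Every element of $\mathscr K$ is a finite sum $\sum_j\Pi\bm R(\bm w_j)$, where the $\bm w_j$ are smooth complex tangential fields with $\Pi\bm w_j=0$.
\end{lemma}

\begin{proof}
These sums form a convex cone in a finite-dimensional space. If the cone is proper, there is $\bm Z\in\mathscr K\setminus\{0\}$ such that $\int_\Gamma\bm Z\cdot\bm R(\bm w)\ge0$ whenever $\Pi\bm w=0$. Choose real smooth functions $\psi$ and $f\not\equiv0$ with $\bm Z\cdot\nabla_\Gamma\psi>0$ on $\supp f$. Put $\bm w_s=(1-\Pi)(fe^{is\psi}\nabla_\Gamma\psi)$. Integration by parts shows that the subtracted projection is $O(s^{-M})$ in every $C^m$, for every $M$. By \eqref{defSR},
\[
\bm R(\bm w_s)=-\frac s4f^2|\nabla_\Gamma\psi|^2\nabla_\Gamma\psi+O(1)\qquad\text{as }s\to\infty .
\]
Thus $\int_\Gamma\bm Z\cdot\bm R(\bm w_s)<0$ for large $s$, a contradiction.
\end{proof}

\subsection{Proof of the main result}

Fix $\Phi$, $K$, $m$ and $\eta$. We call a smooth vector field on $\overline Q$ \emph{good} if its trajectories from $K$ stay in $\Omega$ for $0\le t\le T$ and satisfy \eqref{goal}. The inequality in \eqref{goal} is strict. Hence Corollary \ref{stable}, Theorem \ref{seal}, and cases (b) and (c) of Theorem \ref{vibrate} all turn a good flow into a good flow, provided the approximation is close enough.

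The proof has six steps. The first two produce a good flow with no restriction on its trace. The last four modify the trace until it satisfies \eqref{tang}.

\subsubsection{Step 1: The mean flow}

Let $\bm V=(\partial_t\Phi_t)\circ\Phi_t^{-1}$. This field is divergence free and tangent to $\Gamma$. For $0<t_1<\min(t_0,T)$, take a smooth delayed function $c(t)\in[0,1]$ with $c=1$ for $t\ge t_1$, and set
\[
\bm V_1=(1-c)\bm y^*+c\bm V .
\]
The spatial derivatives of $\bm V_1$ are bounded independently of $t_1$, and $\bm V_1=\bm V$ for $t\ge t_1$. Thus $\bm V_1$ is good if $t_1$ is small.

Consider the \emph{linear} problem
\[
\partial_t\bm y-\Delta\bm y+\Lie_{\bm V_1}\bm y+\nabla p=0,\qquad\dv\bm y=0,\qquad\bm y|_\Gamma=0,\qquad\bm y(0)=\bm y_0 .
\]
The difference $\bm y-(1-c)\bm y^*$ solves a problem \eqref{lin} with smooth delayed data. Hence $\bm y$ is smooth on $\overline Q$ and equals $\bm y^*$ for small $t$. The field $\bm S=\bm V_1-\bm y$ is delayed, divergence free and tangent to $\Gamma$. By construction, $\bm y$ is an $\bm S$-flow and $\bm y+\bm S$ is good.

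\subsubsection{Step 2: A good flow with unrestricted trace}

Approximate $\bm S$ by the drifts $\bm S_j$ of Lemma \ref{drifts}. Corollary \ref{stable} gives $\bm S_j$-flows $\bm y_j\to\bm y$ with zero trace. Fix $j$ so large that $\bm y_j+\bm S_j$ is good. Case (a) of Theorem \ref{vibrate} then gives a good flow $\bm y^{(1)}$ with
\[
\bm y^{(1)}\cdot\bm n=\eps^{-1}\partial_{\bm n}\varphi'\quad\text{on }\Gamma .
\]
The potential is harmonic in $\R^d$, so this function has integral zero on every component of $\Gamma$.

\subsubsection{Step 3: A good flow with tangential trace}

Solving a Poisson equation on each component of $\Gamma$, we write $\bm y^{(1)}\cdot\bm n=\dv_\Gamma\bm q$ with $\bm q$ smooth, tangential and delayed. Theorem \ref{seal}, applied with the open set $\Gamma$, gives a good flow $\bm y^{(2)}$ whose trace $\bm g^{(2)}$ is tangential.

\subsubsection{Step 4: Removal of the Killing component}

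Expand $-\Pi\bm g^{(2)}$ in a basis of $\mathscr K$. By \eqref{squares}, each coefficient is a difference of squares of smooth delayed functions of $t$. Apply Lemma \ref{killing} to the basis vectors and to their negatives. Since $\bm R(a\bm w)=a^2\bm R(\bm w)$ for real $a=a(t)$, we obtain finitely many smooth delayed functions $a_j(t)$ and fields $\bm w_j$ with
\[
\Pi\Big(\bm g^{(2)}+\sum_j\bm R(a_j\bm w_j)\Big)=0,\qquad\Pi\bm w_j=0 .
\]
After dividing the terms into equal parts, we may assume that $|a_j\bm w_j|\le\kappa$.

Apply case (b) of Theorem \ref{vibrate}, with $\chi=1$, to the fields $a_j\bm w_j$ in succession. We obtain a good flow $\bm y^{(3)}$ with trace
\[
\bm g^{(3)}=\bm g^{(2)}+\sum_j\Big(\eps_j^{-1}a_j\re\big(\bm w_je^{it/\eps_j^2}\big)+\bm R(a_j\bm w_j)\Big).
\]
This trace is tangential, and $\Pi\bm g^{(3)}(t)=0$ for every $t$.

\subsubsection{Step 5: Localization of the trace}

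Approximate $\bm g^{(3)}$ in $C^\infty$ by its Bernstein polynomials in $t$. Multiply them by a fixed delayed cutoff that equals one on the time support of $\bm g^{(3)}$. The approximations are finite sums $\sum_ic_i(t)\bm g_i$, with $c_i$ delayed and $\Pi\bm g_i=0$. Write each $c_i$ as a difference of squares, and apply Lemma \ref{standing} to $\pm\bm g_i$. It follows that $\bm g^{(3)}$ is the limit in $C^\infty$ of a delayed sequence of tangential fields of the form
\begin{equation}\label{form}
\bm g_O-\sum_{j=1}^Ja_j(t)^2\bm R(\nabla_\Gamma\phi_j),
\end{equation}
where $\phi_j\in\mathscr H$, the $a_j$ are smooth and delayed, and $\bm g_O(t,\cdot)$ is supported in $O$.

By Corollary \ref{stable}, there is a good flow whose trace is exactly of the form \eqref{form}. After dividing the terms into equal parts, we may assume that $|a_j\nabla_\Gamma\phi_j|\le\kappa$. Choose $\chi\in C^\infty(\Gamma;[0,1])$ equal to one near $\Gamma\setminus O$ and to zero near $\overline{O'}$. For $j=1,\dots,J$ in succession, apply case (c) of Theorem \ref{vibrate} with
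\[
\varphi=a_j(t)\phi_j(x)\sin\theta,\qquad\bm w=-\chi\,a_j\nabla_\Gamma\phi_j .
\]
Near $\Gamma\setminus O$ we have $\bm\xi'+\re(\bm we^{i\theta})=0$ and $\bm R(\bm w)=a_j^2\bm R(\nabla_\Gamma\phi_j)$. By \eqref{vibt}, the $j$th application cancels the $j$th term of \eqref{form} on $\Gamma\setminus O$ and changes nothing else there.

We arrive at a good flow $\bm y^{(4)}$ that vanishes on $\Gamma\setminus O$. By \eqref{vibn} and the definition of $\mathscr H$,
\[
\bm y^{(4)}\cdot\bm n=\sum_j\eps_j^{-1}a_j(t)\cos(t/\eps_j^2)\,\partial_{\bm n}\phi_j=\dv_\Gamma\bm q ,
\]
where $\bm q$ is smooth, delayed, tangential, and compactly supported in $[0,T]\times O'$.

\subsubsection{Step 6: Removal of the normal velocity on the patch}

Apply Theorem \ref{seal} to $\bm y^{(4)}$ and the set $O$. We obtain a good flow whose trace $\bm u$ is smooth, delayed, tangential, and supported in $[0,T]\times\overline O\subset[0,T]\times\Gamma_0$. This flow is the solution of \eqref{NS} with control $\bm u$, and it satisfies \eqref{goal}. The proof of Theorem \ref{main} is complete.\qed

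\section{Applications}\label{sec:appl}

In this section $\Omega$, $\Gamma_0$, $T$ and $\bm y_0$ are as in Theorem \ref{main}. We denote by $\mathcal U$ the set of smooth controls satisfying \eqref{tang} for which \eqref{NS} has a smooth solution. We begin with the problem of Glass and Horsin.

\begin{example}
Let $(M_t)_{0\le t\le T}$ be a smooth isotopy of closed connected embedded curves ($d=2$) or surfaces ($d=3$) in $\Omega$, all enclosing the same volume in $\R^d$. The normal velocity of $M_t$ has mean zero, so it equals $\dv_{M_t}\bm q$ for a smooth tangential field $\bm q$. Extend $\bm q$ and the unit normal $\bm m$ of $M_t$ to be constant along normals, and cut $\bm q$ off inside $\Omega$. The field with components
\[
V_i=\sum_j\partial_j(m_iq_j-m_jq_i)
\]
is divergence free and compactly supported, and its normal component on $M_t$ is $\dv_{M_t}\bm q$. Its flow therefore satisfies $\Phi_t(M_0)=M_t$. By Theorem \ref{main}, some $\bm u\in\mathcal U$ keeps the material surface $X_t(M_0)$ arbitrarily close to $M_t$ in $C^m$, for all $t\in[0,T]$.
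\end{example}

For mixing we use the classical approximation of permutations by incompressible motions \cite{Shn,BG}. We include a proof for a general domain. Let $\mathcal D$ be the group of end points $\Phi_T$ of incompressible motions.

\begin{lemma}\label{perm}
(i) If $f,g\in L^2(\Omega)$ have the same distribution function, then $g$ is an $L^2$ limit of functions $f\circ\Psi$ with $\Psi\in\mathcal D$.

(ii) For every compact $\mathcal C\subset L^2(\Omega)$ and every $\eta>0$, there is $\Psi\in\mathcal D$ such that
\[
\big|(f\circ\Psi,g)-|\Omega|^{-1}(f,1)(g,1)\big|\le\eta\qquad\text{for all }f,g\in\mathcal C .
\]
\end{lemma}

\begin{proof}
Take two cubes of a grid that lie in $\Omega$ and share a face. If $d=2$, fill most of their union with nested smooth convex curves that are symmetric about its center. Use half the enclosed area as a stream function, modified to be constant near the center and near the outermost curve. The unmodified curves have period two, so the time-one map on them is the point reflection. This reflection exchanges the two squares. If $d=3$, multiply the stream function by a cutoff in the third variable.

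The operators $f\mapsto f\circ\Psi$ are isometries of $L^2$, so their strong limits are closed under composition. Consider a finite family of grid cubes in $\Omega$ that is connected through faces. It follows that every permutation of this family is realized by a measure preserving map, equal to the identity outside the cubes, whose composition operator is such a limit. As the grid is refined, these families can be chosen to exhaust $\Omega$.

For (i), replace $f$ and $g$ by their averages on the cubes, and match the cubes in increasing order of these averages. The two distributions converge to the same limit together with their second moments, so the $L^2$ error tends to zero.

For (ii), divide each of the $n$ cubes into $n^d$ equal cubes, and send $n^{d-1}$ of these into each of the original cubes. For functions that are constant on the original cubes and zero elsewhere, the correlation equals $(f,1)(g,1)$ divided by the total volume of the cubes. All the approximations involved are uniform on $\mathcal C$.
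\end{proof}

\begin{corollary}[Mixing]\label{mixing}
Let $\varrho_0\in L^2(\Omega)$. For $\bm u\in\mathcal U$, let $\varrho_{\bm u}$ solve $\partial_t\varrho+\bm y\cdot\nabla\varrho=0$ with $\varrho(0)=\varrho_0$. The closure of $\{\varrho_{\bm u}(T):\bm u\in\mathcal U\}$ in $L^2(\Omega)$ is exactly the set of functions with the same distribution function as $\varrho_0$. Moreover, if $\bar\varrho_0$ is the mean of $\varrho_0$, then
\[
\lim_{\gamma\downarrow0}\ \inf_{\bm u\in\mathcal U}\Big(\frac12\|\varrho_{\bm u}(T)-\bar\varrho_0\|_{H^1(\Omega)'}^2+\frac\gamma2\|\bm u\|^2_{L^2((0,T)\times\Gamma)}\Big)=0 .
\]
\end{corollary}

\begin{proof}
We have $\varrho_{\bm u}(T)=\varrho_0\circ X_T^{-1}$. This function has the distribution of $\varrho_0$, and that property passes to $L^2$ limits. By Corollary \ref{Lp}, every $\Psi\in\mathcal D$ is a limit in measure of maps $X_T$. The associated unitary operators converge strongly, and so do their inverses. Hence $\varrho_0\circ\Psi^{-1}$ lies in the closure of the reachable set. Lemma \ref{perm}(i) gives the first assertion.

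Now apply Lemma \ref{perm}(ii) to the compact set consisting of $\varrho_0$ and the unit ball of $H^1(\Omega)$. It shows that the first term of the cost can be made arbitrarily small. Fix such a control and let $\gamma\to0$.
\end{proof}

The last application realizes relaxation enhancement, a notion due to \cite{CKRZ}, with Navier--Stokes flows driven by the wall.

\begin{corollary}[Heat transfer]\label{heat}
For every diffusivity $\varkappa>0$ and every $\eta>0$, there is $\bm u\in\mathcal U$ such that, for all $\varrho_0\in L^2(\Omega)$, the solution of
\[
\partial_t\varrho+\bm y\cdot\nabla\varrho=\varkappa\Delta\varrho,\qquad\partial_{\bm n}\varrho|_\Gamma=0,\qquad\varrho(0)=\varrho_0
\]
satisfies $\|\varrho(T)-\bar\varrho_0\|\le\eta\|\varrho_0-\bar\varrho_0\|$.
\end{corollary}

\begin{proof}
We may assume that $\bar\varrho_0=0$ and $\|\varrho_0\|=1$. For every control in $\mathcal U$, the mean stays zero, $\|\varrho(t)\|$ is nonincreasing, and $\int_0^T\|\nabla\varrho\|^2\le1/(2\varkappa)$. Put $s=\eta^2/6$ and
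\[
\mathcal C=\{f\in H^1(\Omega):\ (f,1)=0,\ \|f\|\le1,\ \|\nabla f\|^2\le2/(\varkappa T)\}.
\]
Take $\Psi$ from Lemma \ref{perm}(ii), with accuracy $s$. Take a finite set $\mathcal G\subset C_c^\infty(\Omega)$ such that every element of $\mathcal C$ is within distance $s$ of $\mathcal G$ in $L^2$.

Fix a smooth periodic incompressible motion that equals $\mathrm{id}$ during the first quarter of its period and $\Psi$ during the third. Let $\Phi$ run through $n$ periods of it in time $T$. For $g\in\mathcal G$ write $g_t=g\circ X_t^{-1}$. We apply Theorem \ref{main} with $m=1$ and with $K$ containing the supports of all $g\in\mathcal G$. Since $\det\nabla X_t=1$, the control can be chosen so that
\[
\|g_t-g\circ\Phi_t^{-1}\|\le s,\qquad\|\nabla g_t\|\le C\qquad\text{for all }t\in[0,T],\ g\in\mathcal G,
\]
with $C$ independent of $n$. This control does not depend on $\varrho_0$.

In one of the $n$ periods, the integral of $\|\nabla\varrho\|^2$ is at most $1/(2\varkappa n)$. Hence there are times $t_1$ and $t_2$ in its first and third quarters with $\varrho(t_1),\varrho(t_2)\in\mathcal C$. Choose $g\in\mathcal G$ with $\|g-\varrho(t_1)\|\le s$. From $\frac d{dt}(\varrho,g_t)=-\varkappa(\nabla\varrho,\nabla g_t)$ we obtain
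\[
|(\varrho(t_1),g_{t_1})-(\varrho(t_2),g_{t_2})|\le C'/n,
\]
with $C'$ independent of $n$ and $\varrho_0$. Therefore
\begin{align*}
\|\varrho(T)\|^2\le\|\varrho(t_1)\|^2&\le2s+(\varrho(t_1),g_{t_1})
\le3s+C'/n+(\varrho(t_2)\circ\Psi,g)\\
&\le4s+C'/n+(\varrho(t_2)\circ\Psi,\varrho(t_1))\le5s+C'/n .
\end{align*}
It suffices to take $n\ge C'/s$.
\end{proof}

\section{Conclusion}

We have shown that tangential motion of an arbitrarily small part of a closed wall can make a Navier--Stokes fluid follow any incompressible motion approximately, in any prescribed time. For a transported scalar, conservation of the distribution function is the only obstruction to approximate controllability. The value of the $L^2$-penalized mixing problem tends to zero with the penalty.

The controls constructed here are large and oscillate on many separated scales. The proof gives no useful bound on their norms, and the dependence of the minimal cost on $\eta$ and $T$ remains open. The layer expansions also use the smoothness of the wall, so the polygonal domains of \cite{GHMSZ} would require a separate analysis at the corners. A further question is how much of the result survives when the wall speed is bounded or only finitely many actuator shapes are available.

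\end{document}
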